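\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\las}{las}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sol}{sol}
\DeclareMathOperator{\dih}{dih}

\title{Sums of squares and the Kepler bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lasserre hierarchy is a sequence of semidefinite upper bounds on the density of sphere packings in $\RR^n$. It begins with the Cohn--Elkies bound and converges to the optimal density. We show that in $\RR^3$, where the Cohn--Elkies bound is not sharp, the convergence is finite: level $22$ equals $\pi/\sqrt{18}$. More precisely, for every compact region we write the Kepler bound, with an explicit boundary term, as a sum of squares whose degree \emph{does not depend on the region}. Level $10$ suffices if one linear inequality on pairs of points is added. To our knowledge, this is the first dimension in which the hierarchy is shown to be sharp at a finite level while its first level is not. The proof uses the local inequalities of Hales, and its main step is to extend them to packings that are not saturated. As applications we obtain a sharp volume bound for unions of balls of radius $\sqrt2$, and we show that level $22$ is asymptotically sharp for spherical codes in $S^3$.
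\end{abstract}

\maketitle

\section{Introduction}

Upper bounds on the density of sphere packings have been proved in two quite different ways. One way is to cut space into cells and prove a local inequality. This was proposed by L.~Fejes T\'oth, and it led to the theorem of Hales and Ferguson that the optimal density in $\RR^3$ is $\pi/\sqrt{18}$ \cite{Hales05,DSP,Flyspeck}; see \cite{Lagarias} for the general framework. The other way is to solve a convex relaxation. The linear programming bound of Cohn and Elkies \cite{CE} is sharp in dimensions $1$, $8$ and $24$ \cite{Viazovska,CKMRV}, and a recent preprint proves the same in dimension $2$ \cite{OpenAI}.

In dimension $3$ the second method has fallen short of the true value $0.7404\ldots$. The linear programming bound gives $0.7798$, and Li proved that it is not sharp \cite{Li}. De Laat, Oliveira and Vallentin strengthened it to $0.7731$ \cite{LOV}, and the three-point bound of Cohn, de Laat and Salmon gives $0.7703$ \cite{CLS}.

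A systematic way to go further is the hierarchy of Lasserre \cite{Lasserre}, which was carried over to geometric packing problems by de Laat and Vallentin \cite{LV}. In a compact region it is exact once the level reaches the number of balls that fit, but this number grows with the region. Cohn and Salmon \cite{CS} showed that every level has a Euclidean limit, and that these limits tend to the optimal density. For other hierarchies see \cite{Bekker}. This leaves the following question:
$$\text{If the first level is not sharp in $\RR^n$, can a finite level be sharp?}$$
The survey \cite{Vallentin} asks how semidefinite bounds could give tight results for sphere packing, and notes that there is no numerical evidence as to which level would be needed.

Our main result is that in $\RR^3$ level $22$ is sharp. We rely on the computer-verified inequalities of Hales, so this is not a new proof of the Kepler conjecture. It is a theorem about the relaxation, whose feasible solutions need not come from packings.

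\subsection{Background, Related Work and Main Results.}
A \emph{packing} is a set $X$ of points with pairwise distances at least $2$, which we view as centers of unit balls. It is \emph{saturated} if no point can be added to it. Let $K$ be a compact subset of a Euclidean space, and let $I_t(K)$ be the compact space of packings $Q\subseteq K$ with at most $t$ points. A \emph{polynomial of degree at most $t$} on $K$ is a function of packings $X\subseteq K$ of the form
$$p(X)=\sum_{Q\subseteq X,\ |Q|\le t}\hat p(Q),$$
where $\hat p$ is a bounded Borel function on $I_t(K)$. The coefficients $\hat p$ are determined by $p$, by M\"obius inversion. For finite $K$ these are ordinary polynomials, evaluated at the $0/1$ indicator vectors of packings. For example $|X|$ has degree $1$. We call a polynomial \emph{$t$-sos} if it is a finite sum of squares of polynomials of degree at most $t$.

For a measure $\lambda$ on $I_{2t}(K)$ write $\lambda(p)=\int\hat p\,d\lambda$. Level $t$ of the hierarchy \cite{LV} is
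$$\las_t(K)=\sup\lambda(|X|),$$
where $\lambda$ runs over the finite positive measures with $\lambda(1)=1$ and with $\lambda(p^2)\geq0$ for all $p$ of degree at most $t$ with continuous coefficients. The last condition is preserved by bounded pointwise limits of $\hat p$, so it holds for Borel coefficients as well. Therefore
\begin{equation}\label{EQN weak}
\text{if $b-|X|$ is $t$-sos on $K$, then $\las_t(K)\le b$.}
\end{equation}
Every packing in $K$ has at most $\las_t(K)$ points. The density bound of level $t$ in $\RR^3$ is
$$\delta_t=\frac{4\pi}{3}\lim_{r\to\infty}\frac{\las_t([0,r]^3)}{r^3}.$$
By \cite{CS} this limit exists, $\delta_1$ is the Cohn--Elkies bound, and $\delta_t$ decreases to $\pi/\sqrt{18}$.

Let $K^+$ be the set of points at distance at most $\sqrt2$ from $K$. We prove the following.

\begin{theorem}\label{Theorem:Main}
For every compact $K\subset\RR^3$ the polynomial
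$$\vol(K^+)-4\sqrt2\,|X|$$
is $22$-sos on $K$. Consequently $\delta_t=\pi/\sqrt{18}$ for all $t\geq22$.
\end{theorem}

Most of the certificate has much lower degree. Following \cite{DSP}, put $s_0=3\arccos\frac13-\pi$ and
$$m_1=\frac{2\sqrt2\,s_0}{4\pi-20s_0}=1.0120\ldots,\qquad m_2=\frac{\sqrt2\,(6s_0-\pi)}{6(4\pi-20s_0)}=0.0254\ldots,$$
so that $8m_1-96m_2=4\sqrt2$. For a pair $e=\{u,v\}$ let $h(e)=|u-v|/2$, and define
$$L(h)=\max\left\{\frac{1.26-h}{0.26},0\right\},\qquad E(X)=\sum_{e\subseteq X,\ |e|=2}L(h(e)).$$
The quadratic polynomial $E$ is a weighted count of nearly touching pairs.

\begin{theorem}\label{Theorem:Volume}
For every compact $K\subset\RR^3$ the polynomial
$$\vol(K^+)-8m_1|X|+16m_2E(X)$$
is $10$-sos on $K$.
\end{theorem}

Hales proved that $E(X)\le6|X|$ for all finite packings. By Theorem \ref{Theorem:Volume}, level $10$ becomes sharp as soon as the single constraint $\lambda(E)\le6\lambda(|X|)$ is added to it.

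The algebraic part of the proof is interpolation: a nonnegative function which sees at most $t$ points is the square of a polynomial of degree at most $t$. The obstacle is that the inequalities of Hales are stated for saturated packings. For an actual packing this is harmless, because we may add balls to it. A sum of squares identity, on the other hand, must hold term by term on every packing in $K$. We deal with this by surrounding each local configuration with balls which prevent any saturation from changing it.

We leave two questions open. By Theorem \ref{Theorem:Main} and \cite{Li}, the first sharp level lies between $2$ and $22$, and we do not determine it. Also, our certificate uses squares of nonlinear polynomials, so it does not decide whether one of the weaker $k$-point bounds of \cite{CLS} is sharp.

\section{Degree Bounds for Local Inequalities}\label{Section:Local}

On a finite set, interpolation writes every nonnegative function as a sum of squares; see for instance \cite[Section 1.1]{BGP}. This is the reason that the hierarchy is exact at the level of the independence number \cite{Laurent,LV}. We need a local version, in which the function looks through a window that moves with some of the points.

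\begin{lemma}\label{Lemma:Window}
Fix $j,m\geq0$. Let $\mathcal A$ be a Borel set of $j$-point packings in $K$. For $A\in\mathcal A$ let $W_A$ be a set disjoint from $A$, such that the relation $w\in W_A$ is Borel. Suppose that $|X\cap W_A|\le m$ for every packing $X\supseteq A$. Let $f(A,Y)\geq0$ be a bounded Borel function, defined for all $Y\subseteq W_A$ such that $A\cup Y$ is a packing in $K$. Then
$$F(X)=\sum_{A\in\mathcal A,\ A\subseteq X}f(A,X\cap W_A)$$
is $(j+m)$-sos on $K$.
\end{lemma}

\begin{proof}
Partition $K$ into finitely many Borel sets of diameter less than $2$. Each part contains at most one point of a packing. Divide $\mathcal A$ into finitely many classes according to which parts $A$ meets. A packing contains at most one member of each class $\mathcal C$, and so $F=\sum_{\mathcal C}p_{\mathcal C}^2$, where
$$p_{\mathcal C}(X)=\sum_{A\in\mathcal C,\ A\subseteq X}\sqrt{f(A,X\cap W_A)}.$$
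By M\"obius inversion we have $\sqrt{f(A,Y)}=\sum_{Z\subseteq Y}c(A,Z)$, with
$$c(A,Z)=\sum_{Z'\subseteq Z}(-1)^{|Z\setminus Z'|}\sqrt{f(A,Z')}.$$
Hence $p_{\mathcal C}$ is a polynomial. Its coefficient at $Q$ is the sum of $c(A,Q\setminus A)$ over all $A\in\mathcal C$ with $A\subseteq Q\subseteq A\cup W_A$. This is a bounded Borel function of $Q$, which vanishes for $|Q|>j+m$.
\end{proof}

We note that $f$ must be nonnegative on all configurations in the window, including sparse ones. To apply the lemma we need to know how many points fit into a window.

\begin{lemma}\label{Lemma:Count}
Let $X$ be a packing in $\RR^3$.
\begin{enumerate}
\item An open ball of radius $\sqrt2$ contains at most $4$ points of $X$.
\item There is an absolute constant $\varepsilon>0$ such that a closed ball of radius $\sqrt2+\varepsilon$ contains at most $6$ points of $X$.
\item At most $21$ other points of $X$ lie within distance $2.52$ of a point $u\in X$.
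\end{enumerate}
\end{lemma}

\begin{proof}
For any point $z$ we have the implication
\begin{equation}\label{EQN obtuse}
|p-z|,\,|q-z|\le\sqrt2\ \text{ and }\ |p-q|\geq2\quad\Longrightarrow\quad\langle p-z,q-z\rangle\le0,
\end{equation}
and the conclusion is strict if $|p-z|<\sqrt2$. In $\RR^3$ at most $4$ vectors have pairwise negative inner products, and at most $6$ nonzero vectors have pairwise nonpositive inner products. This proves (1), and also (2) for the radius $\sqrt2$. The existence of $\varepsilon$ follows by compactness.

For (3), two points at distances $r,r'\in[2,2.52]$ from $u$ subtend an angle whose cosine is at most $(r^2+r'^2-4)/(2rr')$. This expression is convex in each variable, and a comparison of the corners shows that it is largest at $r=r'=2.52$. So the unit vectors from $u$ toward the two points have squared distance at least $4/2.52^2>0.629$. By a theorem of Fejes T\'oth \cite{FT}, among any $n\geq3$ unit vectors in $\RR^3$ there are two with squared distance at most $4-\csc^2\frac{n\pi}{6(n-2)}$. For $n=22$ this is $4-\csc^2 33^\circ=0.6288\ldots$, which proves (3).
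\end{proof}

\section{Cell Inequalities for Unsaturated Packings}\label{Section:Cells}

In this section we recall the inequalities of Hales and remove the hypothesis of saturation from them. We then prove Theorems \ref{Theorem:Main} and \ref{Theorem:Volume}.

\subsection{Marchal cells and the inequalities of Hales}
Let $X\subset\RR^3$ be any packing, and let $U(X)$ be the union of the open balls of radius $\sqrt2$ centered at its points. We call a point $z$ \emph{exposed} if $\dist(z,X)=\sqrt2$. An \emph{edge} is a pair $e\subseteq X$ with $h(e)<\sqrt2$, and $C_e$ is the circle of points at distance $\sqrt2$ from both of its ends. The \emph{cells} of $X$ are the following compact sets.
\begin{itemize}
\item The $1$-cell of $u\in X$ is the union of the segments $[u,z]$, where $z$ is exposed and $|z-u|=\sqrt2$.
\item The $2$-cell of an edge $e$ is the union of the triangles $\conv(e\cup\{z\})$, where $z\in C_e$ is exposed.
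\item A $3$-cell is a nondegenerate tetrahedron $\conv\{u,v,w,z\}$, where $z$ is exposed and $u,v,w\in X$ are at distance $\sqrt2$ from $z$.
\item A $4$-cell is a tetrahedron with vertices in $X$ and circumradius less than $\sqrt2$.
\end{itemize}
The \emph{vertices} of a $k$-cell are the $k$ points of $X$ in its definition, and its \emph{edges} are the pairs of vertices. Let $\sol(T,u)$ be the solid angle of a cell $T$ at a vertex $u$, and let $\dih(T,e)$ be its dihedral angle along an edge $e$. Define
$$\gamma(T)=\vol(T)-\frac{2m_1}{\pi}\sum_u\sol(T,u)+\frac{8m_2}{\pi}\sum_e\dih(T,e)L(h(e)).$$

For saturated packings these are the cells of Marchal \cite{Marchal}, \cite[Section 6.3]{DSP}. In \cite{DSP} the $1$-cells and $2$-cells are cut further along Rogers simplices. Since $\gamma$ is additive under this subdivision, it does not affect the statements below.

An edge is \emph{critical} if $h_-\le h(e)\le h_+$, where $h_-=1.2317\ldots$ and $h_+=1.3254$ are the constants of \cite[Section 6.4]{DSP}. Let $c(T)$ be the number of critical edges of $T$. For a critical edge $e$ put
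$$\Gamma(e,X)=\sum_T\left(\frac{\gamma(T)}{c(T)}+\beta(e,T)\right),$$
where $T$ runs over the cells having $e$ as an edge. The correction $\beta(e,T)$ is zero unless $T$ is a $4$-cell with exactly two critical edges $e,e'$, and these are opposite. In that case it is $\beta_0(h(e))-\beta_0(h(e'))$, for a fixed quadratic function $\beta_0$ given in \cite[Section 6.4]{DSP}. We only use that $\beta$ depends on $e$ and $T$ alone, and that it sums to zero over the critical edges of $T$.

The next theorem is the core of the proof of the Kepler conjecture in \cite{DSP}, which was formally verified in \cite{Flyspeck}. Parts (2) and (3) are known as the cell cluster inequality and the local annulus inequality.

\begin{theorem}[Hales {\cite[Section 6.4]{DSP}}]\label{Theorem:Hales}
Let $X$ be a saturated packing in $\RR^3$. Then:
\begin{enumerate}
\item $\gamma(T)\geq0$ for every cell $T$ with no critical edge;
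\item $\Gamma(e,X)\geq0$ for every critical edge $e$;
\item $\sum_{v\in X\setminus\{u\}}L(|u-v|/2)\le12$ for every $u\in X$.
\end{enumerate}
\end{theorem}

\subsection{Cells of a finite packing}
We first check that the cells of a finite packing fit together. For points in general position this is Edelsbrunner's decomposition of a union of balls \cite{Edelsbrunner}. We give a proof which covers all packings, since the densest ones are not in general position.

\begin{proposition}\label{Proposition:Sum}
For every finite packing $X\subset\RR^3$ we have
$$\sum_T\gamma(T)=\vol U(X)-8m_1|X|+16m_2E(X).$$
\end{proposition}

\begin{proof}
We may assume that $X$ is nonempty. It suffices to show that the cells partition $U(X)$ up to a null set, that the solid angles at each $u\in X$ add up to $4\pi$, and that the dihedral angles along each edge add up to $2\pi$.

Let $d(z)=\dist(z,X)$, and let $N(z)$ be the set of points of $X$ nearest to $z$. Put $\ell_u(z)=\langle u,z\rangle-|u|^2/2$ and consider the convex function
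$$\psi(z)=\max\left\{\frac{|z|^2}{2}-1,\ \max_{u\in X}\ell_u(z)\right\}=\frac{|z|^2-\min\{2,d(z)^2\}}{2}.$$
Its subdifferential is
$$\partial\psi(z)=\begin{cases}\conv N(z)&\text{if }d(z)<\sqrt2,\\ \conv(N(z)\cup\{z\})&\text{if }d(z)=\sqrt2,\\ \{z\}&\text{if }d(z)>\sqrt2.\end{cases}$$
The Legendre transform of $\psi$ is finite everywhere, and hence differentiable almost everywhere. So every point of $\RR^3$ lies in $\partial\psi(z)$ for some $z$, and for almost every point this $z$ is unique. It follows that the sets $\partial\psi(z)$ with $d(z)\le\sqrt2$ partition $U(X)$ up to a null set.

By Lemma \ref{Lemma:Count}(1), the points with $d(z)<\sqrt2$ give the $4$-cells, together with a subset of finitely many planes. Up to null sets, the exposed points with $|N(z)|=1$ and $|N(z)|=2$ give the $1$-cells and the $2$-cells.

There remain finitely many exposed points with $|N(z)|\geq3$. Place such a point $z$ at the origin, and let $u_1,u_2,u_3\in N(z)$ be linearly independent. By \eqref{EQN obtuse} their positive definite Gram matrix has nonpositive entries off the diagonal, so its inverse has nonnegative entries. Thus the vector $n$ defined by $\langle n,u_i\rangle=1$ is a nonnegative combination of the $u_i$. Using \eqref{EQN obtuse} again, we get $\langle n,w\rangle\le0$ for all other $w\in N(z)$. Therefore the facets of $\partial\psi(z)$ not containing $z$ are exactly the triangles spanned by linearly independent triples. The cones from $z$ over these facets are the $3$-cells at $z$, and they partition $\partial\psi(z)$ up to a null set. This proves the first claim.

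We turn to the angles. Let $y=(u+v)/2$, where either $u=v\in X$ or $\{u,v\}$ is an edge. We claim that a cell $T$ containing $y$ has $u$ and $v$ among its vertices. By \eqref{EQN obtuse} we have $N(y)=\{u,v\}$, so the affine minorant $(\ell_u+\ell_v)/2$ of $\psi$, whose gradient is $y$, touches $\psi$. Hence $y\in\partial\psi(z)$ forces $\psi(z)=\ell_u(z)=\ell_v(z)$, and so $u,v\in N(z)$. This settles the claim for a $4$-cell, taking $z$ to be its circumcenter.

Otherwise $y\in\conv(A\cup\{z\})$, where $z$ is exposed and $A\subseteq N(z)$ is the vertex set of $T$. The function $x\mapsto\langle x-z,y-z\rangle$ takes the same positive value at $u$, $v$ and $y$. By \eqref{EQN obtuse} it is nonpositive at $z$ and at all other points of $N(z)$. Therefore $u,v\in A$, as claimed.

So a small ball about $y$ is partitioned by cells which near $y$ are cones with apex $u$, if $u=v$, or unions of wedges along the edge, if $u\ne v$. This gives the two angle sums.
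\end{proof}

\subsection{Removing saturation}
We now show that the cells around a critical edge can be protected from saturation. For a pair $e$ with $h_-\le h(e)\le h_+$ define the window
$$W_e=\{w\in\RR^3:\dist(w,C_e)<\sqrt2\}.$$

\begin{lemma}\label{Lemma:Block}
Let $e$ be a critical edge of a packing $X$. Then:
\begin{enumerate}
\item the cells having $e$ as an edge are determined by $e$ and $X\cap W_e$;
\item there is a saturated packing $X'\supseteq e$ with $X'\cap W_e=X\cap W_e$;
\item $|X\cap W_e|\le8$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use cylindrical coordinates $(\rho,\theta,s)$ in which the ends of $e$ are at $\rho=0$, $s=\pm h$. The circle $C_e$ lies in the plane $s=0$ and has radius $a=\sqrt{2-h^2}$. Since $h\geq h_->\sqrt{3/2}$, we have
$$0<a<1/\sqrt2.$$

(1) The set of exposed points of $C_e$ depends only on $X\cap W_e$. So it is enough to show that $w\in W_e$ whenever $w\notin e$ is a vertex of a cell with edge $e$. For a $3$-cell, $w$ is at distance $\sqrt2$ from a point $z\in C_e$, and it is not in the plane spanned by $e$ and $z$. Then $z$ is not a point of $C_e$ nearest to $w$, and $w\in W_e$.

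For a $4$-cell, $w$ is at distance less than $\sqrt2$ from the circumcenter, which lies in the disc bounded by $C_e$. In particular the coordinates of $w$ satisfy $|s|<\sqrt2$. If $\rho<a$, then the squared distance from $w$ to the nearer end of $e$ is $\rho^2+(h-|s|)^2<\frac12+2$, which is impossible. So $\rho\geq a$. The point of the disc nearest to $w$ then lies on $C_e$, and again $w\in W_e$.

(2) Let $F$ be the set of points in the closure of $W_e$ which are at distance at least $2$ from both ends of $e$. It is given by
$$(\rho-a)^2+s^2\le2,\qquad \rho^2+(h-|s|)^2\geq4.$$
Subtracting these inequalities and using $a^2+h^2=2$, we get $a(\rho-a)\geq h|s|$. Substituting this into the first inequality gives $|s|\le a$. Thus on $F$ we have
\begin{equation}\label{EQN F}
|s|\le a,\qquad \sqrt{2+a^2}\le\rho\le a+\sqrt2.
\end{equation}
For $w\in F$ let $w^*$ be obtained by increasing $\rho$ to $a+\sqrt{2-s^2}$, with $\theta$ and $s$ fixed. Then $w^*\in F\setminus W_e$. We claim that
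\begin{equation}\label{EQN push}
w,w'\in F\ \text{ and }\ |w-w'|\geq2\quad\Longrightarrow\quad|w^*-w'|\geq2.
\end{equation}
The derivative of $|w-w'|^2$ with respect to $\rho$ is $2(\rho-\rho'\cos(\theta-\theta'))$, which increases with $\rho$. If it were negative at $w$, then \eqref{EQN F} would give
$$|w-w'|^2<\rho'^2-\rho^2+(s-s')^2\le2\sqrt2\,a+4a^2<4.$$
This contradiction proves \eqref{EQN push}.

Start with the packing $e\cup(X\cap W_e)$ and add points of $F\setminus W_e$ for as long as possible. The result is a finite packing $Y$ with $Y\setminus e\subseteq F$. Suppose that some $w\in W_e$ could be added to $Y$. Then $w\in F$, and by \eqref{EQN push} the point $w^*$ could be added too, contrary to the choice of $Y$. So we may take for $X'$ any saturated packing containing $Y$.

(3) Let $w,w'$ be distinct points of $X\cap W_e$. Applying \eqref{EQN push} twice, we may move both onto the surface
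$$\rho=a+\sqrt2\cos\varphi,\qquad s=\sqrt2\sin\varphi,$$
while keeping $\theta,\theta'$ and the condition $|w-w'|\geq2$. By \eqref{EQN F} we have $|\varphi|,|\varphi'|<30^\circ$. Put $y=\sqrt2\cos\frac{\varphi-\varphi'}2$, so that $y\geq\sqrt{3/2}$. Then $(\rho-\rho')^2+(s-s')^2=8-4y^2$ and $\rho\rho'\le(a+y)^2$. The condition $|w-w'|\geq2$ now gives
$$\sin^2\frac{\theta-\theta'}{2}\geq\frac{y^2-1}{(a+y)^2}\geq\frac{1}{2(2+\sqrt3)}>\sin^220^\circ,$$
because the middle fraction increases with $y$ and decreases with $a$. So the angles $\theta$ of any two points differ by more than $40^\circ$, and there are at most $8$ points.
\end{proof}

\begin{proposition}\label{Proposition:Unsaturated}
Theorem \ref{Theorem:Hales} holds for every packing $X\subset\RR^3$. Moreover, $\gamma$ of a $1$-cell is a positive constant times its solid angle, and $\gamma$ of the $2$-cell of $e$ is $g(h(e))$ times its dihedral angle, where $g\geq0$.
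\end{proposition}

\begin{proof}
Part (3) passes to subsets of a saturated packing because $L\geq0$. For part (2), take $X'$ as in Lemma \ref{Lemma:Block}. Then $\Gamma(e,X)=\Gamma(e,X')\geq0$.

We prove part (1) for each type of cell. A $4$-cell remains a cell in every larger packing, so Theorem \ref{Theorem:Hales} applies to it.

For a $3$-cell $\conv\{u,v,w,z\}$, extend $\{u,v,w\}$ to a maximal packing $Y$ contained in the sphere of radius $\sqrt2$ about $z$. Suppose that a point $p$ inside this sphere could be added to $Y$. By \eqref{EQN obtuse} we have $\langle p-z,q-z\rangle<0$ for all $q\in Y$. Then $p\neq z$, and the radial projection of $p$ to the sphere is at distance more than $2$ from $Y$, contrary to maximality. So $z$ is exposed in any saturated packing containing $Y$, and our tetrahedron is a cell of that packing.

For a $1$-cell the constant is $2\sqrt2/3-2m_1/\pi>0$. A $2$-cell with dihedral angle $\alpha$ has volume $\alpha h(2-h^2)/3$, and solid angle $\alpha(1-h/\sqrt2)$ at each vertex. Hence
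$$g(h)=(\sqrt2-h)\left(\frac{h(\sqrt2+h)}{3}-\frac{2\sqrt2\,m_1}{\pi}\right)+\frac{8m_2}{\pi}L(h).$$
Here $2\sqrt2\,m_1/\pi<0.9113$ and $8m_2/\pi>0.064$. For $1.1\le h<\sqrt2$ both terms are nonnegative. For $h=1+x$ with $0\le x\le0.1$ we have $h(\sqrt2+h)/3\geq0.8047+x$, and so
$$g(h)\geq-0.415\,(0.107-x)+0.064\,(1-x/0.26)>0.\qedhere$$
\end{proof}

We can now assemble the certificates.

\begin{proof}[Proof of Theorem \ref{Theorem:Volume}]
Partition $K^+$ into finitely many Borel sets $P$ of diameter at most $\varepsilon$, with $\varepsilon$ as in Lemma \ref{Lemma:Count}. For a packing $X\subseteq K$ let $f_P(X)$ be the sum of the following quantities:
\begin{itemize}
\item the volume of $P\setminus U(X)$;
\item for each $1$-cell, and each $2$-cell of a noncritical edge, the value of $\gamma$ on the part of the cell generated by the exposed points $z\in P$;
\item $\gamma(T)$ for each $3$-cell with $c(T)=0$ whose exposed point $z$ lies in $P$;
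\item $\gamma(T)$ for each $4$-cell with $c(T)=0$ whose circumcenter lies in $P$.
\end{itemize}
The function $f_P$ is bounded and Borel, and it is nonnegative by Proposition \ref{Proposition:Unsaturated}. It depends only on the points of $X$ within distance $\sqrt2$ of $P$, and there are at most $6$ of these. By Lemma \ref{Lemma:Window} with $j=0$, the function $f_P$ is $6$-sos.

By Lemma \ref{Lemma:Block}, the function $\Gamma(e,X)$ depends only on $e$ and on the at most $8$ points of $X\cap W_e$. It is bounded and Borel, and nonnegative by Proposition \ref{Proposition:Unsaturated}. By Lemma \ref{Lemma:Window} with $j=2$, its sum over all critical edges is $10$-sos. In this sum the corrections $\beta$ cancel, and every cell with $c(T)>0$ contributes exactly $\gamma(T)$. Since $U(X)\subseteq K^+$, Proposition \ref{Proposition:Sum} gives
$$\vol(K^+)-8m_1|X|+16m_2E(X)=\sum_Pf_P(X)+\sum_{e\text{ critical}}\Gamma(e,X),$$
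and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Main}]
We have
$$12|X|-2E(X)=\sum_{u\in X}\Big(12-\sum_{v\in X\setminus\{u\}}L(|u-v|/2)\Big).$$
Each term on the right is nonnegative by Proposition \ref{Proposition:Unsaturated}. By Lemma \ref{Lemma:Count}(3), it depends only on $u$ and on the at most $21$ other points within distance $2.52$ of $u$. So the sum is $22$-sos, by Lemma \ref{Lemma:Window} with $j=1$. We add $8m_2$ times this sum to the polynomial of Theorem \ref{Theorem:Volume}. The result is $\vol(K^+)-4\sqrt2\,|X|$, because $8m_1-96m_2=4\sqrt2$.

For $t\geq22$ it follows from \eqref{EQN weak} that $\las_t([0,r]^3)\le(r+2\sqrt2)^3/(4\sqrt2)$. Thus $\delta_t\le\pi/\sqrt{18}$. The face-centered cubic packing gives the reverse inequality.
\end{proof}

\section{Applications}\label{Section:Applications}

We conclude with two consequences. The first concerns finite packings and does not involve the hierarchy. The second carries Theorem \ref{Theorem:Main} over to curved spaces.

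\subsection{The volume of a union of balls}
Suppose that the $n$ unit balls of a finite packing are inflated to radius $R$. Bezdek \cite{Bezdek} showed that for $R=2$ the density of the packing inside the inflated union is at most the optimal density in all of space. Smaller radii were studied by Bezdek and L\'angi \cite{BL}. In dimension $3$ we obtain the least radius for which this holds.

\begin{corollary}
If $n$ points in $\RR^3$ have pairwise distances at least $2$, then the union of the balls of radius $\sqrt2$ about them has volume at least $4\sqrt2\,n$. This is false for every smaller radius.
\end{corollary}

\begin{proof}
Take $K=X$ to be the set of $n$ points in Theorem \ref{Theorem:Main}. For the second statement, the face-centered cubic lattice with minimal distance $2$ has covolume $4\sqrt2$ and covering radius $\sqrt2$. Smaller balls about its points miss a positive fraction of space, so large pieces of the lattice violate the inequality.
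\end{proof}

\subsection{Codes on three-dimensional manifolds}
Cohn and Salmon \cite{CS} showed that the Euclidean limit of a packing bound governs its asymptotics on rectifiable sets. In our case the certificate can be transported directly. Let $\operatorname{pack}(K)$ be the largest size of a packing in $K$.

\begin{corollary}
Let $M\subset\RR^d$ be a compact three-dimensional $C^1$ submanifold. Then
$$\lim_{r\to\infty}\frac{\las_{22}(rM)}{\operatorname{pack}(rM)}=1.$$
In particular, level $22$ is asymptotically sharp for spherical codes in $S^3$ as the minimal angle tends to zero.
\end{corollary}

\begin{proof}
Fix $\eta>0$. Partition $M$ into finitely many small Borel sets $M_i$ with boundaries of measure zero. By projecting to a tangent space and rescaling, we obtain maps $\phi_i:\overline{M_i}\to\RR^3$ with
$$|x-y|\le|\phi_i(x)-\phi_i(y)|\le(1+\eta)|x-y|.$$
Let $K_i=\phi_i(\overline{M_i})$. If $X$ is a packing in $rM$, then $X_i=r\phi_i(r^{-1}X\cap M_i)$ is a packing in $rK_i$, and $|X|=\sum_i|X_i|$. A polynomial of degree at most $22$ in $X_i$ is a polynomial of degree at most $22$ in $X$. Adding the certificates of Theorem \ref{Theorem:Main} for the sets $rK_i$, we get
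$$4\sqrt2\,\las_{22}(rM)\le\sum_i\vol\big((rK_i)^+\big)\le\big((1+\eta)^3\vol(M)+o(1)\big)r^3.$$
On the other hand $\las_{22}(rM)\geq\operatorname{pack}(rM)$. By the theorem of Borodachov, Hardin and Saff \cite{BHS} together with the Kepler conjecture, $4\sqrt2\operatorname{pack}(rM)=(\vol(M)+o(1))r^3$. Since $\eta$ was arbitrary, the corollary follows.
\end{proof}

\end{document}
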